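# The semiclassical limit of the focusing nonlinear Schrödinger equation for typical smooth data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the semiclassical limit of the one-dimensional focusing cubic NLS equation, for all times, for WKB data whose amplitude contains a smooth random component. That component may be fixed, or of any size $e^{-o(1/\hbar)}$. The limit is given by the unique solution of a problem for subharmonic functions in the spectral half-plane. For real data $A$, with any number of humps, the limit is stationary: $|u|^2\rightharpoonup A^2$ at every time. Under a further condition on the noise, $|u|^4\rightharpoonup 2A^4$. It follows that the finite-gap ansatz fails, in every genus and on every open set, for almost every member of a family of smooth bell-shaped data.

## 1. Introduction

### 1.1 The problem and previous results

Consider
$$i\hbar u_t+\tfrac12\hbar^2u_{xx}+|u|^2u=0,\qquad u(x,0)=A(x)e^{iS(x)/\hbar},\tag{1}$$
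and put
$$\rho=|u|^2,\qquad J=\hbar\operatorname{Im}(\bar uu_x),\qquad e=\hbar^2|u_x|^2-|u|^4 .$$
The problem is to find the limits of these densities as $\hbar\to0$. For KdV and defocusing NLS there is the Lax–Levermore theory [LL, JLM]. For (1) the formal limit is an elliptic Euler system, whose Cauchy problem is ill-posed outside the analytic class. The main known results are as follows.

* For analytic data, the Euler system gives the limit for short times (Gérard [Ge], Thomann [Th]).
* Modulated finite-gap asymptotics were obtained for soliton ensembles attached to analytic bell-shaped data (Kamvissis–McLaughlin–Miller [KMM], with [KR]), and for an explicit analytic family (Tovbis–Venakides–Zhou [TVZ]). See [BT, BJM] for the behaviour at singular points.
* For the square barrier, Jenkins and McLaughlin [JM] found the asymptotics up to a finite time.
* For smooth non-analytic data, Hatzizisis and Kamvissis [HK] studied the direct scattering problem; see the survey [FHK]. They argue in [HK, §7] that the finite-gap description persists. The numerical work [CM] shows great sensitivity to analyticity.

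To my knowledge, the limit has not previously been determined for a general class of smooth non-analytic data. It is asked in [KMM, §9.7] whether a probability measure on the data could give the limit a meaning.

Physicists predict that noise turns a modulationally unstable wave into a stationary soliton gas with doubled fourth moment [AZ, G+, B+]. They describe such gases by a kinetic theory [EK, ET]. A hydrodynamic limit of this type was recently proved for the Toda lattice [AN], whose Lax operator is self-adjoint. For focusing NLS there are limit theorems when the scattering data are chosen at random [GGMN]. Here the randomness is in the initial datum.

### 1.2 The data

Fix $0<\beta<1$ and a real even $\chi\in C_c^\infty(-1,1)$ with $\sum_n\chi(\cdot-n)=1$. Let $\Delta_n=\chi(-i\partial_x-n)$. Let $\mathcal A$ be the space of bounded functions with
$$\|f\|_{\mathcal A}=\sum_{n\in\mathbb Z}e^{|n|^\beta}\|\Delta_nf\|_\infty<\infty .$$
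It contains the functions bounded and holomorphic in a strip, and the compactly supported Gevrey functions of order less than $1/\beta$. Put $E(x)=\operatorname{sech}x$. Then $E\mathcal A$ is dense in the Schwartz space.

Fix a real function $\varphi$ whose Fourier transform is Gevrey of order 2, equals 1 on $[-1,1]$, and is supported in $[-2,2]$. Define
$$W=\sum_{m,n\in\mathbb Z}\sigma_n(\xi_{mn}+i\xi'_{mn})\varphi_{mn},\qquad \varphi_{mn}(x)=e^{in(x-m)}\varphi(x-m),\qquad \sigma_n=\frac{e^{-|n|^\beta}}{1+n^2},$$
where the $\xi_{mn},\xi'_{mn}$ are independent and uniform on $[-1,1]$. Every realization satisfies $\|W\|_{\mathcal A}\le C$.

We solve (1) with amplitude $A^\hbar=Ef^\hbar$, in two cases.

* **(C)** $f^\hbar=f_0+\delta W$, where $f_0\in\mathcal A$, and $S$ is real with $S'\in\mathcal A$.
* **(R)** $f^\hbar=f_0+\delta\operatorname{Re}W$, where $f_0\in\mathcal A$ is real, and $S=0$.

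We assume that $\delta=\delta(\hbar)\in(0,1]$ has a limit and that $\hbar\log\delta\to0$. Put
$$A=\lim_{\hbar\to0}A^\hbar,\qquad K=\hbar^{-\beta}+\log(1/\delta),\qquad\text{so that }\hbar K\to0 .$$
If $\delta$ is constant, $A^\hbar=A$ is a random Schwartz function independent of $\hbar$. If, say, $\delta=\hbar^{100}$, then $A=Ef_0$ is prescribed and the noise vanishes in the limit.

### 1.3 Results

Let $\mathbb H$ be the upper half-plane. For $\lambda\in\mathbb H$ put
$$\gamma(y,\lambda)=\Big|\operatorname{Im}\sqrt{(\lambda+S'(y)/2)^2+|A(y)|^2}\Big|,$$
$$L_0(y,\lambda)=y\operatorname{Im}\lambda+\int_{-\infty}^y\big(\gamma(s,\lambda)-\operatorname{Im}\lambda\big)\,ds .$$

**Theorem 1.** (i) *For each $(x,t)\in\mathbb R^2$ there is exactly one continuous function $L(x,t,\cdot)$ on $\mathbb H$ such that*

* (a) $L(x,t,\lambda)-\operatorname{Im}(\lambda x+\lambda^2t)\to0$ *as $\lambda\to\mathbb R\cup\{\infty\}$;*
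* (b) $|L(x,t,\cdot)-L_0(y,\cdot)|$ *is subharmonic for every $y\in\mathbb R$.*

*For large $\lambda$ it has an expansion with continuous real coefficients $I_k(x,t)$:*
$$L=\operatorname{Im}\Big[\lambda x+\lambda^2t+\frac{I_1}{2\lambda}-\frac{I_2}{(2\lambda)^2}+\frac{I_3}{(2\lambda)^3}-\cdots\Big].$$

*In both cases (C) and (R) there are events $G_\hbar$, with $\mathbb P(G_\hbar)\ge1-\exp(-\hbar^{-\beta}/2)$ for small $\hbar$, such that the following hold for every realization and every sequence $\hbar\to0$ along which $G_\hbar$ occurs.*

(ii) $\int_{-\infty}^x\rho(y,t)\,dy\to I_1(x,t)$ *locally uniformly on $\mathbb R^2$. Hence $\rho\to\partial_xI_1$ and $J\to-\partial_tI_1$ as distributions.*

(iii) *If also $\hbar K^3\to0$, then in $\mathcal D'(\mathbb R^2)$*
$$J\to\partial_xI_2,\qquad e\to\partial_xI_3,\qquad |u|^4\to-2(\partial_tI_2+\partial_xI_3).$$

We call such a sequence *good*. The limits therefore hold in probability as $\hbar\to0$. By the Borel–Cantelli lemma, they hold almost surely along any fixed sequence $\hbar_j=O(j^{-c})$, such as $\hbar=1/j$. The hypothesis of (iii) holds if $\beta<1/3$ and $\delta\ge\hbar^N$ for some $N$.

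**Theorem 2 (real data).** *In case (R), $L(x,t,\lambda)=L_0(x,\lambda)+t\operatorname{Im}\lambda^2$. Along every good sequence,*
$$|u(\cdot,t)|^2\rightharpoonup A^2\quad\text{for every }t\in\mathbb R,\qquad J\to0\ \text{ in }\mathcal D'(\mathbb R^2).$$
*If $\hbar K^3\to0$, then also $|u|^4\to2A^4$ and $\hbar^2|u_x|^2\to A^4$ in $\mathcal D'(\mathbb R^2)$.*

There is no hypothesis on the sign of $A$, its critical points, or the eigenvalues of the Lax operator.

**Corollary 3.** (a) *In case (R), suppose $A>0$ and $\hbar K^3\to0$. Along a good sequence, there is no nonempty open subset of $\mathbb R^2$ on which $u$ is a modulated finite-gap wave, of any genus (as defined in §8).*

(b) *Let $s\ge1$. For a dense $G_\delta$ set of real $A\in H^s(\mathbb R)$, there is a sequence $\hbar\to0$ along which the solution with datum $A$ satisfies $|u(\cdot,t)|^2\rightharpoonup A^2$ for all $t$.*

For example, take $A=(1+\delta\operatorname{Re}W)\operatorname{sech}x$, with $\delta$ small and fixed and $\beta<1/3$. This function is positive and has a single critical point, a nondegenerate maximum. It satisfies the assumptions of [HK], including, by [KS], the hypothesis of imaginary eigenvalues. So the finite-gap conclusion of [HK, §7] fails for almost every such $A$. This does not conflict with direct scattering estimates with algebraic errors: Theorem 2 shows that perturbations of size $O(\hbar^\infty)$ can decide the limit.

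Our results concern typical data. They do not determine the limit for an individual unperturbed non-analytic datum.

*Formal interpretation (not used below).* Condition (b) says that $\Delta_\lambda L=\Delta_\lambda L_0(y,\cdot)$ wherever $L=L_0(y,\cdot)$. Differentiating gives $\Delta_\lambda L_x=\kappa L_x$ and $\Delta_\lambda L_t=\kappa L_t$ with a common $\kappa$. These are the soliton gas dispersion relations of [ET], and $L$ plays the role of the height field of [HD].

### 1.4 Method

The proof has three steps.

1. Inverse scattering shows that $u(x,t)$ has total variation at most $\hbar^{-C}$ along bounded segments of initial data. So the linearized flow is typically subexponential in $1/\hbar$.
2. The diagonal Green's function of the Lax operator solves the linearized equation. So it too stays subexponential.
3. This identifies the growth rate of the transfer matrix from $(y,0)$ to $(x,t)$ as $|L-L_0(y,\cdot)|$. Growth rates are subharmonic, which gives (b).

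Step 2 uses the classical squared eigenfunctions [Ka]. That noise restores Weyl-type spectral asymptotics, as in §5, is a phenomenon studied by Hager [Ha]. Condition (b) is analogous to Kruzhkov's entropy condition.

Throughout, $\hbar$ is small. Constants may depend on $\beta,f_0,S$ and on fixed parameters, but not on $\hbar$, $\delta$ or the realization. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm.

## 2. Preliminaries

### 2.1 The space $\mathcal A$

The sampling theorem, applied to each $\Delta_ng$, gives
$$g=\sum_{m,n}c_{mn}\varphi_{mn},\qquad |c_{mn}|=|\Delta_ng(m)|\le e^{-|n|^\beta}\|g\|_{\mathcal A}.\tag{2}$$
The Gevrey condition on $\hat\varphi$ gives
$$\|E\varphi_{mn}\|_{W^{2,1}}\le C(1+n^2)e^{-c|m|^{1/2}}.\tag{3}$$

**Lemma 4.** *$\mathcal A$ is an algebra. If a bounded vector function $g$ solves $\hbar g'=Bg$, and the entries of $B$ are bounded in $\mathcal A$, then $\|g\|_{\mathcal A}\le e^{C\hbar^{-\beta}}\|g\|_\infty$.*

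*Proof.* Let $\|\cdot\|_N$ be the norm with the submultiplicative weight $\min(e^{|n|^\beta},N)$, $N\geq1$. Since $\Delta_n(\Delta_jf\,\Delta_kg)=0$ for $|n-j-k|>3$, we have $\|fg\|_N\le C\|f\|_N\|g\|_N$ uniformly in $N$.

The solution $g$ has bounded derivatives of all orders, so $\|g\|_N<\infty$. For $|n|\ge3$ we have $\|\Delta_ng\|_\infty\le C|n|^{-1}\|\Delta_ng'\|_\infty$. Hence
$$\|g\|_N\le Cn_0e^{n_0^\beta}\|g\|_\infty+C(\hbar n_0)^{-1}\|g\|_N .$$
Take $n_0=2C/\hbar$ and let $N\to\infty$. ∎

### 2.2 Crude bounds

The flow of (1) is global and real analytic on $H^1$, and preserves the Schwartz class. Consider data $q$ in the convex set $\|q\|_2+\|q\|_\infty+\hbar\|q'\|_2\le C$. Conservation of mass and energy, and $\|u\|_\infty^2\le\|u\|_2\|u_x\|_2$, give
$$\|u\|_2\le C,\qquad\|u_x\|_2\le C\hbar^{-2},\qquad\|u\|_\infty\le C\hbar^{-1}.\tag{4}$$
Put
$$M_-(x,t)=\int_{-\infty}^x\rho,\qquad M_+(x,t)=\int_x^\infty\rho,\qquad F_{x,t}(q)=\big(u(x,t),M_+(x,t)\big).$$
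In the norm $\|v\|_2+\hbar^2\|v'\|_2$, the product of three functions is bounded with constant $C\hbar^{-2}$. Gronwall's inequality for the first two variational equations therefore gives
$$\|DF_{x,t}\|+\|D^2F_{x,t}\|\le\exp(C\hbar^{-4})\qquad(|t|\le1/\hbar),\tag{5}$$
where the derivatives are taken on $H^1$.

### 2.3 The Lax pair

We use standard facts for Schwartz potentials [AKNS, FT]. The Lax equations are
$$\hbar\psi_x=(-i\lambda\sigma_3+Q)\psi,\qquad\hbar\psi_t=(-i\lambda^2\sigma_3+\lambda Q+Q_1)\psi,$$
where $\sigma_3=\operatorname{diag}(1,-1)$ and
$$Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad Q_1=\frac i2\begin{pmatrix}|u|^2&\hbar u_x\\\hbar\bar u_x&-|u|^2\end{pmatrix}$$
are skew-Hermitian. Put $\theta=\lambda x+\lambda^2t$. The Jost solutions $\psi_\pm=\mu_\pm e^{\pm i\theta/\hbar}$ solve both equations and are holomorphic in $\mathbb H$. They are normalized by $\mu_-\to(1,0)^T$ as $x\to-\infty$ and $\mu_+\to(0,1)^T$ as $x\to+\infty$. The function $a(\lambda)=\det(\psi_-,\psi_+)=\lim_{x\to+\infty}\mu_{-,1}$ does not depend on $(x,t)$.

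Define the subharmonic functions $\ell_\pm^\hbar=\hbar\log|\mu_\pm|$. We have
$$\hbar\partial_x|\mu_-|^2=-4\operatorname{Im}\lambda\,|\mu_{-,2}|^2,\qquad \hbar\partial_x|\mu_+|^2=4\operatorname{Im}\lambda\,|\mu_{+,1}|^2 .$$
So $\ell^\hbar_\pm$ are monotone and $2\operatorname{Im}\lambda$-Lipschitz in $x$, and
$$\hbar\log|a|\le\ell_-^\hbar+\ell_+^\hbar\le\ell^\hbar_\pm\le0 .\tag{6}$$
For fixed $\hbar$, as $\lambda\to\infty$ in $\overline{\mathbb H}$,
$$\ell^\hbar_\pm=\operatorname{Im}\frac{M_\pm}{2\lambda}+O(|\lambda|^{-2}),\qquad \hbar\log|a|=\operatorname{Im}\Big[\frac{\int\rho}{2\lambda}-\frac{\int J}{(2\lambda)^2}+\frac{\int e}{(2\lambda)^3}\Big]+O(|\lambda|^{-4}).\tag{7}$$

When $a(\lambda)\ne0$, let $P$ be the projection onto $\psi_-$ along $\psi_+$. Then $1\le|P|\le1/|a|$ and
$$\hbar\log|P|=\ell_-^\hbar+\ell_+^\hbar-\hbar\log|a| .\tag{8}$$
Write $v=P_{12}$, $\tilde v=P_{21}$, $p=P_{11}-P_{22}$. The Lax equations give
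$$\hbar v_x=-2i\lambda v-up,\qquad\hbar\tilde v_x=2i\lambda\tilde v-\bar up,\qquad\hbar p_x=2(u\tilde v+\bar uv),\tag{9}$$
and $\hbar v_t=(-2i\lambda^2+i|u|^2)v-(\lambda u+\tfrac i2\hbar u_x)p$. Substitution yields
$$i\hbar v_t+\tfrac12\hbar^2v_{xx}+2|u|^2v+u^2\tilde v=0 .$$
The same equation holds with $(v,\tilde v)$ replaced by $(\bar{\tilde v},\bar v)$. Since $P$ is bounded, (9) also gives
$$v(x)=\frac1\hbar\int_x^\infty e^{2i\lambda(y-x)/\hbar}up\,dy,\qquad\tilde v(x)=-\frac1\hbar\int_{-\infty}^xe^{2i\lambda(x-y)/\hbar}\bar up\,dy .\tag{10}$$
So for each $c\in\mathbb C$, the function $cv+\overline{c\tilde v}$ is an $H^1$ solution of the linearization of (1). Using (9) and $P_{22}(+\infty)=0$, we obtain
$$DF_{x,t}\big[(cv+\overline{c\tilde v})|_{t=0}\big]=\big(cP_{12}+\overline{cP_{21}},\ 2\hbar\operatorname{Re}(cP_{22})\big)(x,t).\tag{11}$$

We also use the following compactness theorem [Hö, Thm. 4.1.9]. A sequence of subharmonic functions on a domain, locally bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

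## 3. The solution oscillates little as a function of the data

**Lemma 5.** *Let $B,D\ge1$. Let $N,\tau$ be holomorphic near $|z|\le2$ and bounded on that disc by $e^D$. Suppose $\tau(0)\ge1$, and that $\tau>0$ and $|N/\tau|\le B$ on $[-1,1]$. Then $\int_{-1}^1|(N/\tau)'|\le CB(D+\log2B)$.*

*Proof.* Taking real and imaginary parts, we may assume $h=N/\tau$ is real on $[-1,1]$. Let $|c|\le B$. By Jensen's formula for $N-c\tau$, the equation $h=c$ has at most $C(D+\log2B-\log|h(0)-c|)$ solutions in $[-1,1]$. The total variation of $h$ is the integral of the number of solutions over $c\in[-B,B]$. ∎

**Proposition 6.** *Let $\hbar=1$ and $R\ge2$. Let $q,V$ be smooth, supported in $[-R,R]$, with $C^3$ norms at most $R$. Then for $|x|,|t|\le R$,*
$$\int_{-1}^1\big|\partial_zF_{x,t}(q+zV)\big|\,dz\le R^C,$$
*with $C$ an absolute constant.*

*Proof.* **Step 1: scattering data of complex pairs.** Replace $(u,\bar u)$ in $Q$ by any smooth pair $(q_1,q_2)$ supported in $[-R,R]$, with $C^3$ norms at most $4R$. For $y\ge R$ write $\mu_-(y)=(a,be^{2i\lambda y})^T$. The ratio $m=\mu_{-,2}/\mu_{-,1}$ solves
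$$m'=2i\lambda m-q_2-q_1m^2,\qquad m(-R)=0 .$$
The function
$$m_0=\frac{q_2}{2i\lambda}+\frac{q_2'}{(2i\lambda)^2}+\frac{q_2''+q_1q_2^2}{(2i\lambda)^3}$$
solves this equation up to $O(R^C|\lambda|^{-3})$. Let $\operatorname{Im}\lambda\ge0$. As long as $|m|,|m_0|\le R^{-2}$, Gronwall's inequality gives $|m-m_0|\le R^C|\lambda|^{-3}$. By continuity this holds on all of $[-R,R]$ if $|\lambda|\ge\Lambda$, where $\Lambda$ is a large fixed power of $R$. Since $m_0(R)=0$,
$$a(\lambda)\ne0,\qquad|b/a|\le R^C|\lambda|^{-3}e^{2R\operatorname{Im}\lambda}\qquad(|\lambda|\ge\Lambda).\tag{12}$$

**Step 2: a formula for the solution.** Let $\Gamma$ consist of the two tails $\{\xi+i/(R|\xi|):|\xi|\ge\Lambda\}$ and the arc in $\mathbb H$, centred at 0, that joins them. Orient it from left to right. For $s\ge0$ put
$$\Omega(s)=\frac1{2\pi}\int_\Gamma\frac ba\,e^{2i\theta}e^{i\lambda s}\,d\lambda .$$
Let $\tilde\Omega$ be the complex conjugate of the same function for the pair $(\bar q_2,\bar q_1)$. Let $H,\tilde H$ be the operators on $L^2(0,\infty)$ with kernels $\Omega(s+s')$ and $\tilde\Omega(s+s')$. They are trace class by Step 3, and depend holomorphically on $(q_1,q_2)$.

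If $q_2=\bar q_1$, then $\tilde H=H^*$, so $\tau:=\det(I+\tilde HH)\ge1$. We claim that the solution with datum $q_1$ then satisfies
$$u(x,t)=-2\tilde\Omega(0)+2\int_0^\infty\tilde\Omega\,Hk,\qquad M_+(x,t)=2\int_0^\infty\Omega k,\qquad k=(I+\tilde HH)^{-1}\tilde\Omega .\tag{13}$$
Replace $q_1$ by $\varepsilon q_1$ with $\varepsilon$ real. For small $\varepsilon$, $a$ has no zeros in $\overline{\mathbb H}$, so $\Gamma$ can be moved to $\mathbb R$. Then (13) is the classical Marchenko solution without solitons [AKNS, FT]. Both sides of (13) are real analytic in $\varepsilon\in[-1,1]$, because $I+H^*H$ is invertible. So (13) holds at $\varepsilon=1$.

**Step 3: determinant bounds.** The operator $H$ is an integral over $\Gamma$ of rank-one operators with kernels $e^{i\lambda s}e^{i\lambda s'}$, whose trace norm is $1/(2\operatorname{Im}\lambda)$. On the tails $|e^{2i\theta}|\le C$. By (12), the tails contribute trace norm at most $R^C$.

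On the arc the integrand is at most $\exp(R^C)$, and $|(\lambda-i)/(\lambda+i)|\le1-R^{-C}$. The coefficients of $e^{i\lambda s}$ in the Laguerre basis of $L^2(0,\infty)$ form a geometric sequence with ratio $(\lambda-i)/(\lambda+i)$. Truncating after $R^{C'}$ terms therefore changes the contribution of the arc by at most 1 in trace norm.

Thus $H$ is the sum of an operator of rank at most $R^C$ and norm at most $\exp(R^C)$, and an operator of trace norm at most $R^C$. The same holds for $\tilde H$, and hence for $\tilde HH$. If $T=T_1+T_2$ with $\operatorname{rank}T_1\le N$, the singular values satisfy $s_{N+j}(T)\le s_j(T_2)$, so
$$|\det(I+T)|\le(1+\|T\|)^Ne^{\|T_2\|_1}.$$
Hence $|\tau|\le\exp(R^C)$. Next, we have the identity
$$\det(I+T)\int g\,(I+T)^{-1}f=\det(I+T+f\otimes g)-\det(I+T).$$
It shows that $\tau$ times either expression in (13) is holomorphic in $(q_1,q_2)$ and bounded by $\exp(R^C)$.

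Take $(q_1,q_2)=(q+zV,\bar q+z\bar V)$. For $z\in[-1,1]$ the conservation laws give $|F_{x,t}|\le R^C$. Lemma 5 finishes the proof. ∎

We return to small $\hbar$, and regard functions of the datum $Efe^{iS/\hbar}$ as functions of $f\in\mathcal A$. Call such a function $F$ *tame* if, uniformly for $f,g$ in each fixed ball of $\mathcal A$,
$$\int_{-1}^1|\partial_zF(f+zg)|\,dz\le\hbar^{-C},\qquad|DF(f)[g]|\le\exp(C\hbar^{-4})\|Eg\|_{W^{2,1}} .$$

**$F_{x,t}$ is tame, uniformly for $|x|\le3\hbar^{-2}$, $|t|\le1/\hbar$.** The second bound follows from (5). For the first, cut off the data smoothly at $|x|\sim\hbar^{-5}$. This changes them by $O(\exp(-c\hbar^{-5}))$ in $H^1$, so by (5) it changes $\partial_zF_{x,t}$ by $o(1)$. Now rescale $x$ and $t$ by $\hbar$, and apply Proposition 6 with $R=\hbar^{-7}$.

We need a second example. Let $\Pi_{x,\lambda}$ be the orthogonal projection onto $\psi=\psi_-(x,0,\lambda)$. Put $\hat\psi=e^{-iS\sigma_3/2\hbar}\psi$. Differentiating the Wronskian $\det(\psi,D\psi[g])$ in $x$ gives
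$$|D\Pi_{x,\lambda}[g]|=\frac{\sqrt2\,|\det(\psi,D\psi[g])|}{|\psi(x)|^2}=\frac{\sqrt2}{\hbar|\psi(x)|^2}\Big|\int_{-\infty}^xE\,(\bar g\hat\psi_1^2+g\hat\psi_2^2)\,dy\Big|.\tag{14}$$

**$\Pi_{x,\lambda}$ is tame, uniformly for $|x|,|\lambda|\le1/\hbar$.** The Volterra equation gives $|\mu_-(-1/\hbar)|\ge1/2$. The Lipschitz bound then gives $|\mu_-(x)|\ge\exp(-C\hbar^{-3})$. With (14), this proves the second bound. Along $f+zg$, both $\mu_-$ and $\bar\mu_-$ extend from real $z$ to entire functions bounded by $e^{C/\hbar}$ for $|z|\le2$. Lemma 5, with $\tau$ a constant multiple of $|\mu_-|^2$, proves the first bound.

From now on, $\|DF\|$ denotes the norm of $DF(f^\hbar)$ on $\mathcal A$ in case (C), and on the real functions in $\mathcal A$ in case (R).

**Lemma 7.** *If $F$ is tame, then $\mathbb E\|DF\|\le\hbar^{-C}/\delta$.*

*Proof.* Consider case (C). Condition on all coefficients except $\xi_{mn}$. The first tameness bound gives $\delta\sigma_n\mathbb E|DF[\varphi_{mn}]|\le\hbar^{-C}$. The same holds for $i\varphi_{mn}$. By (2),
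$$\|DF\|\le\sum_{m,n}e^{-|n|^\beta}\big(|DF[\varphi_{mn}]|+|DF[i\varphi_{mn}]|\big).$$
By (3) and the second tameness bound, the terms with $|m|+|n|>\hbar^{-C_1}$ sum to at most 1, if $C_1$ is large. Each of the polynomially many other terms has expectation at most $\hbar^{-C}/\delta$. In case (R), take real parts in (2) and argue identically. ∎

Define $G_\hbar$ to be the event
$$\iint_{|x|\le3\hbar^{-2},\,|t|\le1/\hbar}\|DF_{x,t}\|\,dx\,dt+\iint_{|x|\le1/\hbar,\ \lambda\in\mathbb H,\ |\lambda|\le1/\hbar}\|D\Pi_{x,\lambda}\|\,dx\,d^2\lambda\ \le\ e^K.\tag{15}$$
By Markov's inequality, its complement has probability at most $\hbar^{-C}\exp(-\hbar^{-\beta})$. The rest of the proof is deterministic.

## 4. The Green's function stays subexponential

**Proposition 8.** *Fix $T,r>1$. Suppose $|x|\le2\hbar^{-2}$, $|t|\le T$, $1/r\le|\lambda|\le r$, $\operatorname{Im}\lambda\ge\hbar$ and $a(\lambda)\ne0$. Then on $G_\hbar$,*
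$$|P(x,t,\lambda)|\le e^{CK}N,\qquad N:=\sup_y|P(y,0,\lambda)| .$$

*Proof.* At $t=0$ write $v=Ee^{iS/\hbar}g_1$, $\tilde v=Ee^{-iS/\hbar}g_2$ and $p=g_3$. By (10) and $E(y)\le e^{|x-y|}E(x)$, we have $\|g\|_\infty\le CN/\hbar$. By (9), $g$ solves a system $\hbar g'=Bg$ whose coefficients are polynomials in $\lambda,\hbar,S',\tanh x,E,f^\hbar,\overline{f^\hbar}$. Lemma 4 gives
$$\|g\|_{\mathcal A}\le e^{CK}N .$$

Let $\mathcal Q=[x,x+\hbar^3]\times[t,t+\hbar^3]$. Only the Hermitian parts of the Lax matrices change $|P|$, and by (4) they are $O(1/\hbar)$. So the values of $|P|$ on $\mathcal Q$ are comparable. Also $\operatorname{tr}P=1$ and $\det P=0$, so
$$|P|\le C(1+|P_{12}|+|P_{21}|).\tag{16}$$

*Case (C).* In (11), the initial perturbation corresponds to $cg_1+\overline{cg_2}\in\mathcal A$. Taking $c=1,i$ and using (15), we get $\iint_{\mathcal Q}(|P_{12}|+|P_{21}|)\le e^{CK}N$. Now (16) and comparability prove the claim.

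*Case (R).* Only real perturbations are controlled, so we use a symmetry. Put $P^\sharp(x,t)=P(x,t,-\bar\lambda)^*$. This projection satisfies (9) with $-\lambda$ in place of $\lambda$. It also satisfies (11), (16) and comparability. Since the datum is real, $P^\sharp=P^T$ at $t=0$.

Put $X=P+P^\sharp$ and $Y=P-P^\sharp$, and add the identities (11) for $P$ and $P^\sharp$. The initial perturbation becomes the real function $2E\operatorname{Re}(c(g_1+g_2))$. We thus control $X_{12},X_{21},X_{22}$. As $\operatorname{tr}X=2$,
$$\iint_{\mathcal Q}|X|\le e^{CK}N .$$

It remains to recover $Y$. We have
$$\hbar X_x=-i\lambda[\sigma_3,Y]+[Q,X].\tag{17}$$
Let $n=\sup_{\mathcal Q}(|P|+|P^\sharp|)$. Fix a time in $[t,t+\hbar^3]$ and let $I=[x,x+\hbar^3]$. By (4) and (9), $X$ and $Y$ vary by at most $C\hbar n$ on $I$. Test (17) against a bump function of integral 1 supported in $I$. This bounds the off-diagonal entries of $Y$ on $I$ by $C\hbar^{-5}\int_I|X|+C\hbar n$. The entries of $X$ obey the same bound. By (16) and comparability,
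$$n\le C+C\hbar^{-5}\int_I|X|+C\hbar n .$$
Absorb the last term and average over time. ∎

## 5. The initial time

Put
$$\ell_0(y,\lambda)=L_0(y,\lambda)-y\operatorname{Im}\lambda,\qquad\alpha(\lambda)=\ell_0(+\infty,\lambda).$$
Let $\alpha^\hbar$ be $\alpha$ with $A^\hbar$ in place of $A$. At $t=0$, the gauge transform $\hat\psi$ of a solution satisfies
$$\hbar\hat\psi'=\begin{pmatrix}-i\zeta&A^\hbar\\-\overline{A^\hbar}&i\zeta\end{pmatrix}\hat\psi,\qquad\zeta=\lambda+S'/2 .\tag{18}$$
With $A$ in place of $A^\hbar$, the eigenvalues of this matrix have real parts $\pm\gamma$. Its Hermitian part is $\operatorname{Im}\lambda\,\sigma_3$, and it is within $|A|$ of the normal matrix $-i\zeta\sigma_3$. Hence $0\le\operatorname{Im}\lambda-\gamma\le|A|$. By dominated convergence, $\ell_0$ and $\alpha$ are continuous and vanish on $\mathbb R\cup\{\infty\}$. They are subharmonic, because $\gamma\ge0$ is harmonic where it is positive.

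**Lemma 9.** *There is $r_0$ such that for $\lambda\in\overline{\mathbb H}$ with $|\lambda|\ge r_0$,*
$$\hbar\log|a|=\alpha^\hbar+O(\hbar),\qquad\sup_y|P(y,0,\lambda)|\le2 .$$

*Proof.* Let $k=\sqrt{\zeta^2+|A^\hbar|^2}\sim\zeta$, so that $\operatorname{Im}k\ge0$. Substitute
$$\hat\psi=Zz,\qquad Z=I+\frac1{i(\zeta+k)}\begin{pmatrix}0&A^\hbar\\\overline{A^\hbar}&0\end{pmatrix}.$$
Then $z'=(-ik\sigma_3/\hbar-Z^{-1}Z')z$, with $\int|Z^{-1}Z'|\le C/|\lambda|$. Since $\operatorname{Im}k\ge0$, the Volterra equations for the two Jost solutions have bounded kernels. So, up to diagonal unitary factors,
$$\mu_-=e^{-\frac i\hbar\int_{-\infty}^y(k-\zeta)}\Big[\tbinom10+O(|\lambda|^{-1})\Big],\qquad\mu_+=e^{-\frac i\hbar\int_y^\infty(k-\zeta)}\Big[\tbinom01+O(|\lambda|^{-1})\Big].$$
Both claims follow. ∎

We take $r_0$ so large that the following expansion, and its analogue for $\alpha^\hbar$, converge for $|\lambda|\ge r_0$:
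$$\alpha=\operatorname{Im}\Big[\frac{\int|A|^2}{2\lambda}-\frac{\int|A|^2S'}{(2\lambda)^2}+\frac{\int(|A|^2S'^2-|A|^4)}{(2\lambda)^3}-\cdots\Big].\tag{19}$$

**Lemma 10.** *Fix $\lambda\in\mathbb H$. Suppose solutions of (18) satisfy $\hbar\log|\hat\psi|\to\Phi$ locally uniformly along a sequence $\hbar\to0$. Then $|\Phi'|=\gamma$ almost everywhere.*

*Proof.* The function $\Phi$ is Lipschitz. Let $y_0$ be a point of differentiability. On $[y_0-h,y_0+h]$, for small $\hbar$, the matrix in (18) is $B_0+O(h)$ with $B_0$ constant. For each $\varepsilon>0$ there is a basis in which $B_0$ is diagonal up to an error $\varepsilon$. This gives $|\Phi'(y_0)|\le\gamma_0:=\gamma(y_0,\lambda)$.

If $\gamma_0>0$, diagonalize $B_0$ exactly, with $z_1$ the growing coordinate. Then $n=|z_1|^2-|z_2|^2$ satisfies $\hbar n'\ge2(\gamma_0-Ch)|z|^2$. If $n(y_0)\ge0$, then $n(y_0+\hbar)\ge c|z(y_0)|^2$, and $n$ grows exponentially to the right. Otherwise $-n$ grows exponentially to the left. Hence
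$$\max_\pm\Phi(y_0\pm h)\ge\Phi(y_0)+h(\gamma_0-Ch).$$
Let $h\to0$. ∎

**Proposition 11.** *Every good sequence has a subsequence along which, for almost every $\lambda\in\mathbb H$,*
$$\hbar\log|a|\to\alpha,\qquad\ell_-^\hbar(y,0,\lambda)\to\ell_0(y,\lambda)\ \text{ for all }y,\qquad\sup_y\hbar\log|P(y,0,\lambda)|\to0 .$$

*Proof.* **Step 1: upper bounds.** Fix $\lambda$. Write $\psi=\psi_-(\cdot,0,\lambda)$ and $n=|\psi_1|^2-|\psi_2|^2$. Then
$$\hbar n'\ge2(\operatorname{Im}\lambda-|A^\hbar|)|\psi|^2,\qquad\hbar(\log|\psi|)'=\operatorname{Im}\lambda\cdot n/|\psi|^2 .\tag{20}$$
Choose $X$ with $|A^\hbar(y)|\le\frac12\operatorname{Im}\lambda$ for $|y|\ge X$. Integrating the first inequality from $-\infty$ gives $\ell^\hbar_-(y)\ge-\int_{-\infty}^y|A^\hbar|$ for $y\le-X$.

So the functions $\ell_-^\hbar(\cdot,0,\lambda)$ are precompact, and every limit $\ell$ has $\ell(-\infty)=0$. By Lemma 10, $|\ell'+\operatorname{Im}\lambda|=\gamma$, so $\ell\le\ell_0$. The same argument applies to $\ell_+^\hbar$. By monotonicity in $y$, we get, uniformly on $\mathbb R$,
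$$\ell_-^\hbar\le\ell_0+o(1),\qquad\ell_+^\hbar\le\alpha-\ell_0+o(1).$$
By (6) and (8), all three claims hold at every $\lambda$ for which
$$\liminf\hbar\log|a(\lambda)|\ge\alpha(\lambda).\tag{21}$$

**Step 2: case (R).** By Lemma 9 and compactness, a subsequence of $\hbar\log|a|$ converges almost everywhere to a subharmonic function $\tilde\alpha$. By Step 1, $\tilde\alpha\le\alpha$. By Lemma 9, equality holds for $|\lambda|>r_0$. Since $S=0$, $\alpha$ is harmonic in each of the two open quadrants. The maximum principle gives $\tilde\alpha=\alpha$ there.

**Step 3: case (C).** Pass to a subsequence with $\sum e^{-K}<\infty$. By (15) and the Borel–Cantelli lemma, for almost every $(x,\lambda)$ we eventually have $\|D\Pi_{x,\lambda}\|\le e^{2K}$. Fix such a pair and put $h=E(\hat\psi_1^2,\hat\psi_2^2)$. For real $g$, apply (14) to $g$ and $ig$:
$$\Big|\int_{-\infty}^xgh\Big|\le e^{2K}\|g\|_{\mathcal A}|\psi(x)|^2 .$$
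Let $N=\sup_{y\le x}|h(y)|$. Since $|h'|\le C|h|/\hbar$, there is $y_0\le x-\hbar$ with $|h(y_0)|\ge cN$. For every $y\in\mathbb R$,
$$|h(y)1_{y\le x}-h(y_0)|\le CN|y-y_0|/\hbar .$$
Take $g(y)=\Lambda\hbar^{-1}\varphi(\Lambda(y-y_0)/\hbar)$, with $\Lambda$ a large constant. It has integral 1, so $|\int_{-\infty}^xgh|\ge cN/2$. Its spectrum lies in $|\xi|\le2\Lambda/\hbar$, so $\|g\|_{\mathcal A}\le e^{CK}$. Therefore
$$E(y)|\psi(y)|^2\le e^{CK}|\psi(x)|^2\qquad(y\le x).$$
Since $\hbar K\to0$, for almost every $\lambda$ each limit of $\hbar\log|\psi|$ is nondecreasing. By Lemma 10 and Step 1, it equals $L_0(\cdot,\lambda)$.

It remains to pass to $+\infty$. We have $L_0(X+1)>L_0(X)$. By the mean value theorem and (20), $n\ge c|\psi|^2$ at some point of $[X,X+1]$. Integrate (20) from that point, and use $|\psi_1|^2\ge n$ and $a=\lim\mu_{-,1}$. We obtain
$$\liminf\hbar\log|a|\ge\ell_0(X+1,\lambda)-\int_X^\infty|A| .$$
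Letting $X\to\infty$ proves (21). ∎

## 6. Proof of Theorem 1(i) and (ii)

### Uniqueness

Let $L,L'$ both satisfy (a) and (b), and suppose $L(\lambda_0)>L'(\lambda_0)$. The function $y\mapsto L_0(y,\lambda_0)$ is continuous and onto $\mathbb R$. So for some $y$ we have $L>L_0(y,\cdot)>L'$ near $\lambda_0$. There,
$$L-L'=|L-L_0(y,\cdot)|+|L'-L_0(y,\cdot)|$$
is subharmonic. Thus $(L-L')_+$ is subharmonic on $\mathbb H$. By (a) and the maximum principle it vanishes. By symmetry $L=L'$.

### Existence and convergence

Take a good sequence and points $p_\hbar\to(x,t)$. Pass to a subsequence as in Proposition 11. By compactness, $\hbar\log|a|\to\alpha$ and $\ell_-^\hbar(y,0,\cdot)\to\ell_0(y,\cdot)$ in $L^1_{\rm loc}(\mathbb H)$. By (6), we may also assume that $\ell^\hbar_\pm(p_\hbar,\cdot)$ converge in $L^1_{\rm loc}$ to subharmonic functions $\ell_\pm\le0$.

By Propositions 8 and 11, $\hbar\log|P(p_\hbar,\cdot)|\to0$ almost everywhere. By (8), this convergence holds in $L^1_{\rm loc}$, and
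$$\ell_-+\ell_+=\alpha .$$
This identity holds everywhere, since both sides are subharmonic. The $\ell_\pm$ are upper semicontinuous and their sum is continuous, so both are continuous. Since $\alpha\le\ell_-\le0$, the function $L=\operatorname{Im}\theta+\ell_-$ satisfies (a).

To prove (b), let $q=(y,0)$. Let $\mathcal T(\lambda)$ be the transfer matrix of the Lax pair from $q$ to $p_\hbar$. It is entire in $\lambda$ and has determinant 1. Put
$$D=\hbar\log|\psi_-(p_\hbar)|-\hbar\log|\psi_-(q)| .$$
Since $|\mathcal T|=|\mathcal T^{-1}|$, we have $\hbar\log|\mathcal T|\ge|D|$. On the other hand,
$$\mathcal Tw=\frac{\psi_-(p_\hbar)\det(w,\psi_+(q))+\psi_+(p_\hbar)\det(\psi_-(q),w)}{a},$$
so
$$|\mathcal T|\le e^{D/\hbar}|P(q)|+e^{-D/\hbar}|P(p_\hbar)| .$$
As at $p_\hbar$, we have $\hbar\log|P(q)|\to0$ in $L^1_{\rm loc}$. Hence the subharmonic functions $\hbar\log|\mathcal T|$ converge in $L^1_{\rm loc}$ to the continuous function $|L-L_0(y,\cdot)|$. This proves (b).

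For any $A\in E\mathcal A$, good sequences with limit amplitude $A$ exist: use case (C) with $f_0=A/E$ and $\delta=\hbar$. So $L$ always exists. By uniqueness, along every good sequence and for all $p_\hbar\to(x,t)$,
$$\ell^\hbar_\pm(p_\hbar,\cdot)\to\ell_\pm(x,t,\cdot)\quad\text{in }L^1_{\rm loc}(\mathbb H).\tag{22}$$

For $|\lambda|>r_0$, $\alpha$ is harmonic, and hence so are $\ell_\pm$. Schwarz reflection gives the expansion in Theorem 1. Call the coefficients $I_k^\pm$, so that $I_k^-=I_k$. For a function $w$ on $\mathbb H$, define
$$\mathcal I_k(w;r)=(-1)^{k-1}(2r)^k\,\frac2\pi\int_0^\pi w(re^{i\vartheta})\sin k\vartheta\,d\vartheta .$$
Then $I_k^\pm=\mathcal I_k(-\ell_\pm;r)$ for $r>r_0$. By (6) and Lemma 9, $\ell^\hbar_\pm$ are uniformly bounded for $|\lambda|\ge r_0$. So (22) implies
$$\frac1{r_0}\int_{3r_0}^{4r_0}\mathcal I_k(-\ell_\pm^\hbar(x,t,\cdot);r)\,dr\to I_k^\pm(x,t).\tag{23}$$
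Because (22) allows moving points, this convergence is locally uniform and the limits are continuous. This proves (i).

### The density

By the Riesz–Herglotz theorem, a nonnegative superharmonic function on $\mathbb H$ has the form $w=c\operatorname{Im}\lambda+\int\mathcal K(\lambda,z)\,d\nu(z)$. Here $c\ge0$, $\nu$ is a positive measure on $\overline{\mathbb H}$, and
$$\mathcal K(\lambda,z)=\frac1{2\operatorname{Im}z}\log\Big|\frac{\lambda-\bar z}{\lambda-z}\Big|\quad(z\in\mathbb H),\qquad\mathcal K(\lambda,z)=\frac{\operatorname{Im}\lambda}{|\lambda-z|^2}\quad(z\in\mathbb R).$$
Expanding the logarithm gives Carleman's formula
$$\mathcal I_1(w;r)=2cr^2+2\int\min(1,r^2/|z|^2)\,d\nu(z).\tag{24}$$
In particular, $\mathcal I_1(w;r)$ is nondecreasing in $r$.

We claim that on $G_\hbar$, for $|x|\le2\hbar^{-2}$, $|t|\le T$ and $r\ge r_0$,
$$0\le M_\pm(x,t)-\mathcal I_1(-\ell^\hbar_\pm(x,t,\cdot);r)\le C\hbar K .\tag{25}$$
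The lower bound follows from monotonicity and (7). For the upper bound it suffices to estimate the sum of the two differences at $r=r_0$. By (8), (19), Lemma 9 and conservation of mass, this sum equals
$$\mathcal I_1(\hbar\log|P|;r_0)+O(\hbar).$$
On the part of the semicircle with $\operatorname{Im}\lambda\ge\hbar$, Proposition 8 and Lemma 9 give $\hbar\log|P|\le C\hbar K$. The rest has length $O(\hbar)$, and there $\hbar\log|P|\le-\hbar\log|a|\le C$. This proves (25).

Now (23) and (25) give $M_-\to I_1$ locally uniformly. Since $\partial_tM_-=-J$, this proves (ii). ∎

## 7. Proof of Theorem 1(iii)

We must show that no momentum or energy escapes to $\lambda=\infty$. Put $\eta=\hbar K$. All estimates are uniform for $|t|\le T$.

**Step 1: a priori bounds.** We claim that for every interval $I$ of length $\hbar$,
$$m_I:=\int_I|u|^2\le C\eta .\tag{26}$$
If $I\subset[-2\hbar^{-2},2\hbar^{-2}]$, this follows from (25) at $r=r_0$ and the Lipschitz bound on $\ell_-^\hbar$. For the other intervals, (4) gives $|\frac d{dt}\|xu\|_2|\le\hbar\|u_x\|_2\le C/\hbar$. So the mass in $|x|\ge\hbar^{-2}$ is $O(\hbar^2)$.

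Next, $\|u\|^2_{L^\infty(I)}\le m_I/\hbar+2m_I^{1/2}\|u_x\|_{L^2(I)}$. Multiply by $m_I$ and sum over a partition of $\mathbb R$. This gives $\|u\|_4^4\le CK(1+\hbar\|u_x\|_2)$. By conservation of energy,
$$\|u\|_4^4+\hbar^2\|u_x\|_2^2\le CK^2 .\tag{27}$$

**Step 2: cutting the solution.** Choose smooth real $\chi_\pm$ with $\chi_-^2+\chi_+^2=1$ and $\chi_\pm(s)=1$ for $\pm s\ge1$. For $x$ in a compact set, let
$$u_\pm(y)=\chi_\pm((y-x)/\hbar)\,u(y,t).$$
Let $a_\pm$ be the coefficient $a$ of the potential $u_\pm$. Let $\nu_\pm$ be the measure representing $w_\pm=-\hbar\log|a_\pm|$. In $\mathbb H$ it is carried by the zeros of $a_\pm$. Outside a compact set it is a rapidly decreasing density on $\mathbb R$. Expanding $\mathcal K$ and comparing with (7) gives the trace formulas
$$\int|u_\pm|^2=2\int d\nu_\pm,\qquad\int J[u_\pm]=\int p_2\,d\nu_\pm,\qquad\int e[u_\pm]=\int p_3\,d\nu_\pm,$$
where $p_2=-4\operatorname{Re}z$ and $p_3=8(\operatorname{Re}z)^2-\frac83(\operatorname{Im}z)^2$.

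Every zero $z$ of $a_\pm$ has $\operatorname{Im}z\le CK$. Indeed, let $\kappa=\operatorname{Im}z\ge1$. The integral equation for the bounded eigenfunction, the Cauchy–Schwarz inequality and (26) give
$$1\le\sup_s\frac1\hbar\int e^{-\kappa|s-y|/\hbar}|u_\pm(y)|\,dy\le C(K/\kappa)^{1/2}.$$

**Step 3: comparison with the Jost solutions.** Evaluate the Wronskian $a_\pm$ at $x\pm\hbar$. There, one normalized Jost solution of $u_\pm$ agrees with that of $u$, and the other has norm at most 1. Hence
$$w_\pm\ge w_\pm^0:=-\ell_\pm^\hbar(x\pm\hbar,t,\cdot).$$
By (24), (25) and (26), for $r\ge r_0$,
$$2\int d\nu_\pm-C\eta\le\mathcal I_1(w_\pm^0;r)\le\mathcal I_1(w_\pm;r)\le2\int d\nu_\pm .$$
Using (24) at $r=r_0$, we deduce
$$\nu_\pm(|z|>2r_0)\le C\eta,\qquad\mathcal I_1(w_\pm-w_\pm^0;r)\le C\eta .$$
Since $|\sin k\vartheta|\le k\sin\vartheta$, every nonnegative $w$ satisfies $|\mathcal I_k(w;r)|\le C\,\mathcal I_1(w;r)$ for bounded $r$. Apply this to $w_\pm-w_\pm^0$ and to the potential of $\nu_\pm|_{\{|z|>2r_0\}}$. For $3r_0\le r\le4r_0$ and $k=2,3$ we get
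$$\mathcal I_k(w_\pm^0;r)=\int_{|z|\le2r_0}p_k\,d\nu_\pm+O(\eta).$$

Put $d_\pm=\int_{|z|>2r_0}(\operatorname{Re}z)^2\,d\nu_\pm\ge0$. The corresponding integral of $(\operatorname{Im}z)^2$ is $O(K^2\eta)=O(\hbar K^3)=o(1)$. By (23), locally uniformly in $x$,
$$\int e[u_\pm]=I_3^\pm+8d_\pm+o(1),\qquad\Big|\int J[u_-]-I_2\Big|\le4d_-+o(1).\tag{28}$$

**Step 4: the defects vanish.** Write $\chi_\pm$ also for the rescaled cutoffs. We have $J[u_-]=\chi_-^2J$. Integration by parts gives
$$\Big|\int e[u_\pm]-\int\chi_\pm^2e\Big|\le C\int_{|y-x|\le\hbar}(|u|^2+|u|^4)\,dy .$$
By (27), the right side is $O(\hbar K^2)=o(1)$ in $L^1(dx)$. By (19) and conservation of energy, $\int e=I_3^-+I_3^++o(1)$. Adding the two energy identities in (28) therefore shows that $d_\pm\to0$ in $L^1_{\rm loc}(dx)$.

Replacing $\chi_-^2$ by a sharp cutoff costs $O(\hbar K^2)$ in $L^1(dx)$. Hence, in $L^1_{\rm loc}(\mathbb R^2)$,
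$$\int_{-\infty}^xJ\to I_2,\qquad\int_{-\infty}^xe\to I_3 .$$
Finally, conservation of momentum reads
$$-\partial_t\int_{-\infty}^xJ=e+\tfrac12|u|^4-\tfrac14\hbar^2\rho_{xx}.$$
Passing to the limit proves (iii). ∎

## 8. Real data

*Proof of Theorem 2.* The function $L_0(x,\lambda)+t\operatorname{Im}\lambda^2$ satisfies (a). To check (b), suppose $x\ge y$ and put
$$h=\int_y^x\gamma(s,\lambda)\,ds+t\operatorname{Im}\lambda^2 .$$
Then $h$ is subharmonic. Since $S=0$, it is harmonic off the imaginary axis. On that axis $\operatorname{Im}\lambda^2=0$, so $h\ge0$ there. Thus $|h|$ is subharmonic where $h>0$ and harmonic where $h<0$. Hence $|h|$ is subharmonic. The case $x<y$ is the same after changing signs.

By uniqueness, this function is $L$. Its expansion gives $I_1=\int_{-\infty}^xA^2$, $I_2=0$ and $I_3=-\int_{-\infty}^xA^4$. Apply Theorem 1, using $\hbar^2|u_x|^2=e+|u|^4$. ∎

We say that $u$ is a *modulated finite-gap wave of genus $g$* on an open set $O$ if the following holds. There are monic polynomials $\mathcal R(\lambda;x,t)$ of degree $2g+2$, with simple roots, continuous in $(x,t)\in O$. The function $X\mapsto u(x+\hbar X,t)$ differs by $o(1)$ from a finite-gap potential with spectral curve $w^2=\mathcal R$, locally uniformly in $(X,x,t)$. The phases of that potential may depend arbitrarily on $(\hbar,x,t)$. This includes the ansatz of [KMM] and [HK, §7].

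We use two standard properties of finite-gap potentials [BBEIM], uniform in the phases and locally uniform in the curve. They are bounded. And for large $\operatorname{Im}\lambda$, the Baker–Akhiezer solution with $|\psi_2|<|\psi_1|$ satisfies
$$\log\frac{|\psi(X)|}{|\psi(0)|}=X\operatorname{Im}\mathsf p(\lambda)+O(1),$$
where $\mathsf p'$ is a polynomial divided by $\sqrt{\mathcal R}$.

*Proof of Corollary 3.* (a) Suppose such a set $O$ exists. Shrink it to a rectangle on which $|u|$ and the approximating potentials are at most $B$. Fix $t$. By (22) and the Lipschitz bound, along a subsequence and for almost every $\lambda$, we have $\hbar\log|\psi_-|\to L$ locally uniformly in $x$. Fix such a $\lambda$ with $\operatorname{Im}\lambda$ large compared with $B$ and $r_0$.

The ratio $m=\psi_{-,2}/\psi_{-,1}$ satisfies
$$\hbar m_x=2i\lambda m-\bar u-um^2,\qquad\hbar\partial_x\log|\psi_-|=\operatorname{Im}\lambda\,\frac{1-|m|^2}{1+|m|^2}.$$
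In $O$, this flow preserves the unit disc and contracts it at rate at least $c/\hbar$. Since $L$ is strictly increasing in $x$, $m$ enters the disc within each fixed interval once $\hbar$ is small. By contraction, on compact subintervals $m$ is $o(1)$-close to the Baker–Akhiezer ratio of the approximating potential.

Average the second identity over intervals of length $N\hbar$. Let $\hbar\to0$ and then $N\to\infty$. We get $\gamma(x,\lambda)=\operatorname{Im}\mathsf p(\lambda;x,t)$. By continuity this holds for all $\lambda$ with large imaginary part. So
$$\mathsf p'=\lambda/\sqrt{\lambda^2+A(x)^2},$$
and $\mathcal R/(\lambda^2+A^2)$ is the square of a rational function. Since $\mathcal R$ has simple roots, $\mathcal R=\lambda^2+A^2$.

The approximating potentials are therefore plane waves of modulus $A$, and $|u|\to A$ locally uniformly in $O$. This contradicts $|u|^4\to2A^4$.

(b) Let $U_k$ be the set of real $A\in H^s$ for which some $\hbar<1/k$ satisfies
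$$\sup_{|x|,|t|\le k}\Big|M_-(x,t)-\int_{-\infty}^xA^2\Big|<\frac1k .$$
This set is open, by continuity of the flow. By Theorem 2 it contains $E(f_0+\delta\operatorname{Re}W)$ almost surely, for every real $f_0\in\mathcal A$ and every fixed $\delta\in(0,1]$. So it is dense. The set $\bigcap_kU_k$ has the required property. ∎
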